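\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Diam}{Diam}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Random heteropolymers: a Parisi formula, first-order folding,
and replica symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
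\maketitle

\begin{abstract}
We analyze the random-bond heteropolymer of Garel and Orland in its
mean-field normalization. This is a simple random walk on $\Z^d$ in which
every pair of monomers has its own Gaussian contact energy. We prove that
the quenched free energy is given by a Parisi formula, in every dimension
and at every temperature.

For $d\ge3$ the polymer scales to Brownian motion at all temperatures above
the critical one, and the transition is of first order. In every dimension
and at all temperatures below the critical one, the polymer is folded: its
diameter is logarithmic in its length, and the distance between any two
monomers has an exponential tail.

At low temperature the folded polymer is a glass, in that the overlap
between the contact maps of two independent samples keeps fluctuating in
the thermodynamic limit. In high dimension this holds throughout the folded
phase, so the polymer passes directly from a Brownian coil to a glass.

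\medskip
\noindent\textit{Keywords:} Random heteropolymer, quenched measure, Parisi
formula, first-order phase transition, replica symmetry breaking.

\noindent\textit{AMS 2020 subject classification:} Primary: 60K35;
Secondary: 82B44, 82D30, 82D60.
\end{abstract}

\section{Introduction and main results}

\subsection{The random-bond model}

Our subject is the random-bond heteropolymer, proposed as a model of protein
folding by Garel and Orland \cite{GO88a} and by Shakhnovich and Gutin
\cite{SG}. Let $\{S_i\}_{i\ge0}$ be the simple random walk on $\Z^d$ started
at the origin, with law $\P$ and expectation $\E$. Let $\{g_{ij}\}_{i,j\ge0}$
be independent standard normal \emph{couplings}, with law $\PP$ and
expectation $\EE$. The \emph{energy} of a chain of $N$ monomers is
\begin{equation}
 H_N(S):=\frac1{\sqrt N}\sum_{0\le i,j<N}g_{ij}\one_{\{S_i=S_j\}}.
\end{equation}
For $\beta\ge0$ and a set $A$ of paths, put
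\begin{equation}
 Z_N(\beta;A):=\E[\e^{\beta H_N}\one_A],\quad
 Z_N(\beta):=\E\,\e^{\beta H_N},\quad
 \P_N^\beta(A):=\frac{Z_N(\beta;A)}{Z_N(\beta)}.
\end{equation}
Brackets $\langle\cdot\rangle$ denote the average over independent samples,
or \emph{replicas}, from the quenched measure $\P_N^\beta$.

We write $L_N^x:=\#\{i<N:S_i=x\}$ and $L_N^\star:=\max_xL_N^x$, and we call
$\rho_x:=L_N^x/N$ the \emph{profile} of the path. The \emph{contact overlap}
of two paths is
\begin{equation}
 Q(S,S'):=\frac1{N^2}\sum_{i,j<N}\one_{\{S_i=S_j,\;S'_i=S'_j\}}=|R|^2,
 \qquad R_{xy}:=\frac1N\sum_{i<N}\one_{\{S_i=x,\;S'_i=y\}},
\end{equation}
where $|\cdot|$ is the Euclidean norm of a vector or matrix. Thus
$\EE H_N(S)H_N(S')=NQ(S,S')$ and $Q(S,S)=|\rho|^2$. The overlap is unchanged
when a lattice symmetry is applied to either path.

Hu, Khoshnevisan and Wouts \cite{HKW} studied the companion model of
\cite{GO88b}, in which $g_{ij}/\sqrt N$ is replaced by $q_iq_j/N$ for
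independent charges $q_i$. They proved Brownian scaling at high temperature,
a first-order transition, and a logarithmic diameter at sufficiently low
temperature. In both models the normalization is the one that keeps the
energy extensive without a hard core. The charged polymer has a coupling
matrix of rank one. The random-bond model, which describes monomers carrying
many independent charges \cite{GOP}, is a spin glass.

Its interest for physics lies in the prediction that folding comes with
freezing and broken replica symmetry; see \cite{BW,GO88a,SG,MMM} and the
review \cite{GOP}. The replica computations are carried out with excluded
volume or in a mean-field geometry, and mostly concern a globule that has
already collapsed. The review asks whether folding resembles
crystallization or a glass transition, and it mentions the direct
transition from the swollen to the frozen phase as still to be studied.

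We know of no rigorous treatment of this model. Its annealed version is the
self-attracting walk of Brydges and Slade \cite{BS} and of Bolthausen and
Schmock \cite{BoS}. Later work on charged polymers \cite{CHPP,BHP,Po}
concerns repulsive couplings of rank one. If the $S_i$ are made independent
with finitely many values, $H_N$ becomes the Potts spin glass. Its Parisi
formula is due to Panchenko \cite{PaPotts}, following Guerra \cite{Gu} and
Talagrand \cite{Ta}; see \cite{Chen,CM,BCHIM} for general vector spins. Those
theorems are stated for independent bounded spins, although \cite{Chen}
remarks that its method is not confined to product measures. Our spins form
a Markov chain on an infinite set. Mass may spread out or split among
distant places, and this loss of compactness causes the folding transition.

The rest of this section states the results. Section~\ref{sec:proofs}
contains the proofs, and the appendix contains the estimates on local times
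that they use.

\subsection{The free energy}

A \emph{box} is a set $\Lambda=\{-k,\dots,k\}^d$ with $k\ge1$. For even $n$,
let $\E_{n,\Lambda}$ be the expectation $\E$ restricted, without
normalization, to the \emph{loops} that stay in $\Lambda$ and have $S_n=0$.

The order parameter is a nondecreasing step function $\pi$ from $[0,1]$ to
the positive semidefinite matrices indexed by $\Lambda$. Write $\pi=\pi_j$ on
$(\zeta_j,\zeta_{j+1}]$, where $0=\zeta_0<\dots<\zeta_{r+1}=1$, and set
$\pi_{-1}:=0$. For $t\ge0$ and $0\le j\le r$, let $h_t^j\in\R^\Lambda$ be
independent centered Gaussian vectors with covariance $\pi_j-\pi_{j-1}$.
Given $\lambda\in\R^\Lambda$, define
\begin{equation}\label{eq:rec}
\begin{split}
 X_r&:=\ln\E_{n,\Lambda}\exp\sum_{t<n}\Big[\sqrt2\,\beta\sum_{j=0}^rh_t^j(S_t)
   -\beta^2\pi_r(S_t,S_t)+\beta^2\lambda(S_t)\Big],\\
 X_{j-1}&:=\zeta_j^{-1}\ln\EE_j\,\e^{\zeta_jX_j}\quad(1\le j\le r),\qquad
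 \psi_n(\pi,\lambda):=\EE X_0,
\end{split}
\end{equation}
where $\EE_j$ integrates $(h_t^j)_{t\ge0}$. The recursion is monotone, and
additive over independent summands. Concatenation of loops therefore shows
that $\psi_n$ is superadditive, so
\begin{equation}
 \Psi_\Lambda(\pi,\lambda):=\lim_n\frac{\psi_n(\pi,\lambda)}n
 =\sup_n\frac{\psi_n(\pi,\lambda)}n
\end{equation}
exists. When $r=0$ it is the Lyapunov exponent of a product of independent
random transfer matrices.

\begin{theorem}[Parisi formula]\label{thm:parisi}
For all $d\ge1$ and $\beta\ge0$, $N^{-1}\ln Z_N(\beta)$ converges a.s.\ and in
$L^1$ to
\begin{equation}
 F(\beta)=\sup_{\Lambda}\sup_{\lambda\in\R^\Lambda}\inf_\pi
 \left\{\Psi_\Lambda(\pi,\lambda)+\frac{\beta^2}2
 \left(\int_0^1|\pi(u)|^2\dd u-|\lambda|^2\right)\right\}.
\end{equation}
The function $F$ is nonnegative, nondecreasing and convex.
\end{theorem}

Define $\beta_c:=\sup\{\beta\ge0:F(\beta)=0\}$.

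\begin{proposition}\label{prop:bc}
We have $F(\beta)\ge\beta/15-\ln(2d)$, and hence $\beta_c\le15\ln(2d)$.
Moreover, $\beta_c>0$ if and only if $d\ge2$.
\end{proposition}

\subsection{The delocalized phase}

Let $\mathscr S_N$ interpolate linearly the values
$\mathscr S_N(k/N)=S_k/\sqrt N$, and let $\mathscr B$ be Brownian motion with
covariance $d^{-1}\mathrm{Id}$. Put $p_n:=\P\{S_{|n|}=0\}$,
$v_1:=\sum_{n\in\Z}p_n$ and $v_2:=\sum_{n\in\Z}p_n^2$.

\begin{theorem}\label{thm:coil}
Suppose $d\ge3$ and $\beta<\beta_c$. As $N\to\infty$:
\begin{enumerate}
\item $\P_N^\beta\{L_N^\star>\varepsilon N\}\to0$ in probability for every
$\varepsilon>0$. In particular $\EE\langle Q(S,S')\rangle\to0$.
\item $\langle f(\mathscr S_N)\rangle\to\E f(\mathscr B)$ in probability for
every bounded continuous $f$ on $C([0,1];\R^d)$.
\item $\ln Z_N(\beta)$ converges in law to a normal variable with mean
$\beta^2(v_1-v_2)/2$ and variance $\beta^2v_2$.
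\end{enumerate}
\end{theorem}

\subsection{A first-order phase transition}

Both the energy per monomer and the largest occupation of a site jump at
$\beta_c$.

\begin{theorem}\label{thm:fo}
If $d\ge3$, then
\begin{equation}
 \lim_{\beta\downarrow\beta_c}\frac{F(\beta)}{\beta-\beta_c}\in(0,\infty).
\end{equation}
Also, there is $\eta>0$ such that $\P_N^\beta\{L_N^\star>\eta N\}\to1$ in
probability for all $\beta\in(\beta_c,2\beta_c]$.
\end{theorem}

\subsection{The folded phase}

The localization results of \cite{HKW} rest on an explicit ground state.
None is available here. We use a cavity argument instead, which works all
the way to the critical point.

\begin{theorem}[Logarithmic diameter]\label{thm:fold}
For every $d\ge1$ and every $\beta>\beta_c$ there are $c,C\in(0,\infty)$ such
that
\begin{equation}\label{eq:tail}
 \EE\,\P_N^\beta\{\|S_i-S_j\|_1\ge u\}\le C\e^{-cu}
 \qquad\text{for all $N$, all $i,j<N$ and all $u\ge0$},
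\end{equation}
and
\begin{equation}\label{eq:diam}
 \lim_{N\to\infty}\EE\,\P_N^\beta\big\{c\ln N\le\Diam\{S_i:i<N\}\le C\ln N\big\}=1.
\end{equation}
\end{theorem}

\subsection{The breaking of replica symmetry}

The thermal fluctuations of the overlap are measured by
\begin{equation}
 \mathscr V_N(\beta):=\EE\big\langle\big(Q(S,S')-\langle Q(S,S')\rangle\big)^2\big\rangle .
\end{equation}
We say that \emph{replica symmetry is broken} at $\beta$ if
$\liminf_N\mathscr V_N(\beta)>0$. This concerns the model itself, with no
perturbation of the Hamiltonian and no average over $\beta$.

\begin{theorem}[The glass phase]\label{thm:rsb}
There are absolute constants $\beta_0$ and $d_0$ such that:
\begin{enumerate}
\item For every $d\ge1$, replica symmetry is broken at all
$\beta\ge\beta_0\vee30\ln(2d)$.
\item If $d\ge d_0$, then $\beta_c\ge(\ln d)/40$, and replica symmetry is
broken at all $\beta>\beta_c$.
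\end{enumerate}
\end{theorem}

The theorem comes from the following inequality, which does not use the
chain structure.

\begin{proposition}\label{prop:rsb}
For every $\beta>0$ there are $C_\beta$ and $N_\beta$ such that, for
$N\ge N_\beta$,
\begin{equation}
 \frac{\EE\langle H_N\rangle}N\le307\,\beta^{-1/4}+C_\beta\sqrt{\mathscr V_N(\beta)}.
\end{equation}
This remains true, with the same constants, if $\P$ is replaced by any
nonrandom law on $(\Z^d)^N$.
\end{proposition}

In particular the inequality survives conditioning on the profile, so it
does not merely detect a coexistence of several shapes. For the
Sherrington--Kirkpatrick model, the failure of replica symmetry at low
temperature is classical \cite{PS,To}, and much finer results are now known
\cite{AL}. The classical proofs refute an explicit replica-symmetric formula.
The proof of Proposition~\ref{prop:rsb} uses no formula for the free energy.

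\begin{remark}
Our values of $\beta_0$ and $d_0$ are very large. We do not decide whether a
replica-symmetric folded phase precedes the glass in low dimension. The
number of levels of symmetry breaking, the behavior at $\beta_c$, and the
order of the transition for $d=2$ also remain open.
\end{remark}

\section{Proofs}\label{sec:proofs}

We assume $\beta>0$, since the case $\beta=0$ is elementary. Distances in
$\Z^d$ are $\ell^1$ distances. For a set $I$ of monomers, $H_N^I$ is the part
of $H_N$ with $i,j\in I$.

\subsection{Estimates on partition functions}

Let $\mu$ be a measure on a finite set, $U$ a centered Gaussian field on that
set with $\Var U\le s^2$, and $W(U,\mu):=\ln\int\e^U\dd\mu$. We use four
standard facts.
\begin{enumerate}
\item[(G1)] Each tail of $W-\EE W$ at $t$ is at most $\e^{-t^2/(2s^2)}$.
Consequently,
\[
 \EE W\Big(U,\sum_{k\le K}\mu_k\Big)\le\max_k\EE W(U,\mu_k)+\ln K+s\sqrt{2\ln K}.
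\]
\item[(G2)] If $U'$ is a Gaussian field independent of $U$, then by Jensen's
inequality $0\le\EE W(U'+U,\mu)-\EE W(U',\mu)\le s^2/2$.
\item[(G3)] (Kahane's inequality \cite{Ka}.) The quantity
$\EE W(U-\frac12\Var U,\mu)$ does not increase when the covariance of $U$ is
increased entrywise.
\item[(G4)] The function $t\mapsto\EE W(tU,\mu)$ is convex and even, hence
nondecreasing for $t\ge0$. If $U=H_N$, it is $2N$-Lipschitz.
\end{enumerate}
For the last assertion, let $\Gamma$ be the $N\times N$ matrix with entries
$(g_{ij}+g_{ji})/(2\sqrt N)$. Then $|H_N|\le N\|\Gamma\|_{\rm op}$ and
$\EE\|\Gamma\|_{\rm op}\le2$. We also need to control the principal
submatrices $\Gamma_B$.

\begin{lemma}\label{lem:sparse}
Let $\mathcal G_N$ be the event that
$\|\Gamma_B\|_{\rm op}\le5(|B|/N)^{1/3}$ for every set $B$ of monomers. Then
$\PP(\mathcal G_N^c)=O(1/N)$.
\end{lemma}

\begin{proof}
The norm of an $m\times m$ standard Gaussian matrix exceeds $2\sqrt m+t$ with
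probability at most $\e^{-t^2/2}$. Take $t^2=4m\ln(\e N/m)$. There are at most
$(\e N/m)^m$ sets of size $m$, so the total probability of failure is at most
$\sum_{m=1}^N(m/\e N)^m=O(1/N)$. Finally,
$4\sqrt{u\ln(\e/u)}\le5u^{1/3}$ for $0<u\le1$.
\end{proof}

\subsection{Loops in a box}

Fix a box $\Lambda$. For even $n$, with $\rho$ the profile of the $n$ monomers
of the loop, put
\[
 z_n(t):=\EE\ln\E_{n,\Lambda}\e^{tH_n},\qquad
 \varphi_n(\lambda):=\EE\ln\E_{n,\Lambda}
 \exp\Big(\beta H_n-\frac{\beta^2n}2|\rho-\lambda|^2\Big).
\]

\begin{lemma}\label{lem:box}
The limit $\Phi_\Lambda(\lambda):=\lim_n\varphi_n(\lambda)/n
=\sup_n\varphi_n(\lambda)/n$ exists. If
$F_\Lambda:=\sup_\lambda\Phi_\Lambda(\lambda)$, then $z_n(\beta)/n\to F_\Lambda$
and $z_n(\beta)\le nF_\Lambda+O(\sqrt{n\ln n})$.
\end{lemma}

\begin{proof}
We follow Guerra and Toninelli \cite{GT}. The exponent in $\varphi_n$ equals
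\begin{equation}\label{eq:expand}
 \beta H_n-\tfrac12\Var(\beta H_n)+\beta^2\sum_{t<n}\lambda(S_t)-\tfrac12\beta^2n|\lambda|^2 .
\end{equation}
Let $n=n_1+n_2$ and keep only the loops with $S_{n_1}=0$. By convexity,
$n|R|^2\le n_1|R^{(1)}|^2+n_2|R^{(2)}|^2$, where $R^{(1)},R^{(2)}$ are the
overlap matrices of the two parts. The right side is the covariance of a sum
of two independent energies. So (G3) gives
$\varphi_n\ge\varphi_{n_1}+\varphi_{n_2}$, which proves the first assertion.

Clearly $\varphi_n\le z_n(\beta)$. There are at most $(n+1)^{|\Lambda|}$
profiles, so (G1) gives
$z_n(\beta)\le\sup_\lambda\varphi_n(\lambda)+O(\sqrt{n\ln n})$.
\end{proof}

To identify $\Phi_\Lambda$ we use the following form of the Parisi formula for
vector spins, due to H.-B.~Chen \cite[Theorem 1.1]{Chen}.

\begin{theorem}[Chen]\label{thm:chen}
Let $\mu$ be a probability measure on the unit ball of $\R^D$. Let
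$\xi:\R^{D\times D}\to\R$ be differentiable and convex, with $\xi(0)=0$ and
$\xi(a)=\xi(a^\top)$, and suppose that $\xi$ and $\nabla\xi$ are nondecreasing
on the positive semidefinite cone. Let $U_b$ be a centered Gaussian field on
$(\R^D)^b$ with covariance $b\,\xi(b^{-1}\sum_k\tau_k{\tau'_k}^{\top})$. Then, as
$b\to\infty$, $b^{-1}\EE W(U_b-\frac12\Var U_b,\mu^{\otimes b})$ converges to
\[
 \inf_p\Big\{\EE\ln\iint\e^{h(\alpha)\cdot\tau-\frac12\tau\cdot\nabla\xi(p(1))\tau}
 \dd\mu(\tau)\dd\mathfrak R(\alpha)
 +\frac12\int_0^1[p\cdot\nabla\xi(p)-\xi(p)]\dd u\Big\}.
\]
Here $p$ ranges over the nondecreasing left-continuous positive semidefinite
paths on $[0,1]$, $\mathfrak R$ is the Ruelle cascade whose overlap
$\alpha\wedge\alpha'$ is uniform on $[0,1]$, and $h$ is centered Gaussian with
covariance $\nabla\xi(p(\alpha\wedge\alpha'))$.
\end{theorem}

\begin{lemma}\label{lem:parisi}
$\Phi_\Lambda(\lambda)=\inf_\pi\{\Psi_\Lambda(\pi,\lambda)
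+\frac12\beta^2(\int_0^1|\pi|^2-|\lambda|^2)\}$.
\end{lemma}

\begin{proof}
Call the expression in braces $\mathscr P(\pi)$, and define $\mathscr P_n(\pi)$ by
replacing $\Psi_\Lambda$ with $\psi_n/n$. Thus
$\mathscr P=\lim_n\mathscr P_n=\sup_n\mathscr P_n$. Let $\varphi_{n,b}$ be
$\varphi_{nb}$ restricted to concatenations of $b$ loops of length $n$. The
previous proof shows that $b\varphi_n\le\varphi_{n,b}\le\varphi_{nb}$.

Regard each of these loops as one spin,
$\tau(t,x):=n^{-1/2}\one_{\{S_t=x\}}$, in dimension $D=n|\Lambda|$. Let $\mu$ be
proportional to the loop measure weighted by
$\exp(\beta^2\sum_t\lambda(S_t))$. For a $D\times D$ matrix $a$, put
$\hat a(x,y):=\sum_ta((t,x),(t,y))$. The field $\beta H_{nb}$ is a quadratic
form in the spins, and its covariance is as in Theorem~\ref{thm:chen} with
\[
 \xi(a)=\beta^2n|\hat a|^2,\qquad\nabla\xi(a)=2\beta^2n\,\mathrm{Id}_n\otimes\hat a .
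\]
All the hypotheses hold. The functional depends on $p$ only through
$\pi=\hat p$, and every $\pi$ arises, from $p=n^{-1}\mathrm{Id}_n\otimes\pi$.

For step functions the cascade integral is evaluated by the recursion
\eqref{eq:rec}; see \cite[Theorem 2.9]{PaBook}. We use that integral to define
$\psi_n$ for all paths. The overlap $\alpha\wedge\alpha'$ remains uniform under
the averaged Gibbs measure \cite[Theorem 4.4]{PaBook}, \cite[Section 4]{CM}.
Hence Gaussian interpolation gives the usual bound
\begin{equation}\label{eq:lip}
 |\psi_n(\pi,\lambda)-\psi_n(\pi',\lambda)|\le\beta^2n\int_0^1|\pi-\pi'| .
\end{equation}
So step functions suffice in the infimum, and by \eqref{eq:expand},
$\varphi_{n,b}/(nb)\to\inf\mathscr P_n$ as $b\to\infty$. It follows that
$\varphi_n/n\le\inf\mathscr P_n\le\Phi_\Lambda(\lambda)$. In particular
$\inf\mathscr P\ge\Phi_\Lambda(\lambda)$.

For the converse, choose step functions $\pi^n$ with
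$\mathscr P_n(\pi^n)\le\Phi_\Lambda(\lambda)+1/n$. By \eqref{eq:lip},
$\psi_n(\pi,\lambda)/n\ge\psi_2(0,\lambda)/2-\beta^2\int|\pi|$, so
$\int|\pi^n|^2$ is bounded. By monotonicity and Helly's theorem, there is a
subsequence along which $\pi^n$ converges in $L^1$ and $\int|\pi^n|^2$
converges. Given $\delta>0$, \eqref{eq:lip} then provides $m$ such that
$\mathscr P_n(\pi^m)\le\mathscr P_n(\pi^n)+\delta$ for all larger $n$ in the
subsequence. Letting $n\to\infty$ gives
$\mathscr P(\pi^m)\le\Phi_\Lambda(\lambda)+\delta$.
\end{proof}

\subsection{A single globule (proof of Theorem \ref{thm:parisi})}

Let $F^*:=\sup_\Lambda F_\Lambda$. For the box of radius $k$ we have
$z_n(0)/n\to\ln\cos(\frac\pi{2k+2})$. Hence $0\le F^*\le\beta^2/2$ by (G2).

When $F^*>0$, put $\varepsilon:=F^*/(100\beta^2)$. Call a path
\emph{$\Lambda$-folded} if, after a translation, its profile satisfies
\begin{equation}\label{eq:folded}
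 \rho(\Lambda)\ge1-\varepsilon\qquad\text{and}\qquad
 \Phi_\Lambda(\rho|_\Lambda)\ge F^*/2 .
\end{equation}

\begin{proposition}\label{prop:cc}
We have $\limsup_NN^{-1}\EE\ln Z_N(\beta)\le F^*$. If $F^*>0$, there is a box
$\Lambda$ such that
$\limsup_NN^{-1}\EE\ln Z_N(\beta;\text{\rm not $\Lambda$-folded})<F^*$.
\end{proposition}

This is a concentration-compactness argument; compare \cite{BoS,MV} for
models without disorder. A globule that holds a fraction $m$ of the monomers
feels the inverse temperature $\beta\sqrt m$. It therefore contributes at most
$m^{3/2}F^*$, and splitting is unfavorable.

\begin{proof}
Fix $\eta\in(0,1)$ and an integer $M\ge2$. Let $K:=\lceil1/\eta\rceil$, and let
$\Lambda$ have radius $2M^{K^2+1}$. We write $o_M(1)$ for quantities that do
not depend on $N$ and vanish as $M\to\infty$ with $\eta$ fixed.

\emph{Step 1: Skeletons.} Call a site $x$ \emph{heavy} if $\rho_x>\eta$. There
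are fewer than $K$ heavy sites. So for some $r\in\{M,M^2,\dots,M^{K^2}\}$, no
two heavy sites are at a distance in $(r,Mr]$; take the least such $r$. Being
within distance $r$ is then an equivalence relation on the heavy sites. Call
its classes \emph{clusters}, and let $x_c$ be the lexicographically first site
of the cluster $c$.

List the times of visits to heavy sites, and cut the list wherever two
consecutive times differ by more than $Mr$. The time interval spanned by each
piece is a \emph{run}. There are at most $N/(Mr)+1$ runs. Each run visits a
single cluster $c$ and stays in $x_c+\Lambda$. Let $I_c$ be the union of the
runs of $c$.

The \emph{skeleton} of the path records the heavy sites, the first and last
times of each run, the positions at those times, and the vectors
$\lambda^c:=\rho_{x_c+\cdot}|_\Lambda$. The heavy sites and the $\lambda^c$ take
polynomially many values. Hence there are at most $\exp(No_M(1)+o(N))$
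skeletons. By (G1), at the price of an error $No_M(1)+o(N)$, it suffices to
bound $\EE\ln Z_N(\beta;\Sigma)$ uniformly, where $\Sigma$ is the set of paths
with one given skeleton.

\emph{Step 2: From runs to loops.} Consider the ways of placing the runs of
$c$ inside $x_c+\Lambda$, with the prescribed endpoints and with occupation
numbers at most $N\lambda^c$. Let $Y_c$ be the sum of
$\exp(\beta H_N^{I_c})$ over these placements, with weight $1/(2d)$ per step.

Join $x_c$ to the first run, each run to the next, and the last run to $x_c$,
by fixed paths in $x_c+\Lambda$ of between $1$ and $r$ steps. This gives a loop
of some length $n_c\ge|I_c|$. For large $N$, the number of added steps, summed
over all clusters, is at most $3N/M$. Give the added monomers independent
couplings, which by (G2) can only raise the expected logarithm. Then
$\EE\ln Y_c$ is at most $\ln(2d)$ times the number of added steps, plus
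\begin{equation}\label{eq:loop}
 \EE\ln\E_{n_c,\Lambda}\big[\exp(\beta\sqrt{n_c/N}\,H_{n_c})\,\one_{\mathcal L_c}\big],
\end{equation}
where $\mathcal L_c$ is the set of loops obtained, translated by $-x_c$.

\emph{Step 3: All clusters have $|I_c|\le uN$, where $u\le1$.} Two monomers
that share a heavy site belong to the same $I_c$. So on $\Sigma$ the field
$H_N-\sum_cH_N^{I_c}$ has variance at most $\eta N$, and it is independent of
$\sum_cH_N^{I_c}$. By (G2) and the independence of the increments in different
runs,
\[
 \EE\ln Z_N(\beta;\Sigma)\le\tfrac12\beta^2\eta N+\sum_c\EE\ln Y_c .
\]
Now $\sqrt{n_c/N}\le\sqrt u+\sqrt{3/M}$. By (G4) and $z_n(0)\le0$, the quantity
\eqref{eq:loop} is at most
$\sqrt u\,z_{n_c}(\beta)+2\beta n_c\sqrt{3/M}$. Since
$\sum_cn_c\le N(1+3/M)$, Lemma~\ref{lem:box} yields
\begin{equation}\label{eq:caseA}
 \EE\ln Z_N(\beta;\Sigma)\le N\big(\sqrt u\,F^*+\tfrac12\beta^2\eta+o_M(1)\big)+o(N).
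\end{equation}
Take $u=1$, and let $M\to\infty$ and then $\eta\to0$, to get the first
assertion.

\emph{Step 4: One cluster has $|I_c|\ge(1-\varepsilon)N$, but
$\Phi_\Lambda(\lambda^c)<F^*/2$.} The field $H_N-H_N^{I_c}$ has variance at most
$2\varepsilon N$. Thus
$\EE\ln Z_N(\beta;\Sigma)\le\beta^2\varepsilon N+\EE\ln Y_c$. The profile
$\rho'$ of a loop in $\mathcal L_c$ satisfies
$\|n_c\rho'-N\lambda^c\|_1\le(\varepsilon+3/M)N$, and so
\[
 |\rho'-\lambda^c|^2\le\|\rho'-\lambda^c\|_1\le2(\varepsilon+3/M).
\]
By (G4), the quantity \eqref{eq:loop} is at most
$\varphi_{n_c}(\lambda^c)+N(\beta^2\varepsilon+o_M(1))$. Therefore
\begin{equation}\label{eq:caseB}
 \EE\ln Z_N(\beta;\Sigma)\le N\big(\tfrac12F^*+2\beta^2\varepsilon+o_M(1)\big)
 =N\big(0.52\,F^*+o_M(1)\big).
\end{equation}

A path that is not $\Lambda$-folded falls under Step 3 with $u=1-\varepsilon$,
or under Step 4. The second assertion follows from \eqref{eq:caseA} and
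\eqref{eq:caseB} on choosing $\eta$ small and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parisi}]
For even $N$ we have $\EE\ln Z_N(\beta)\ge z_N(\beta)$. For odd $N$, (G2) and
(G4) give $\EE\ln Z_N(\beta)\ge z_{N-1}(\beta)-2\beta$. With
Proposition~\ref{prop:cc}, this shows $N^{-1}\EE\ln Z_N(\beta)\to F^*$.
Convergence a.s.\ and in $L^1$ follows from (G1), the formula from
Lemma~\ref{lem:parisi}, and convexity and monotonicity from (G4).
\end{proof}

\subsection{The critical point (proof of Proposition \ref{prop:bc})}

Split the odd monomers into two halves $B$ and $B'$. Put the even monomers at
$0$ and those of $B$ at $e_1$. Put $i\in B'$ at $e_1$ or $-e_1$ according as
$N^{-1/2}\sum_{j\in B}(g_{ij}+g_{ji})$ is positive or not. This variable has
variance $\frac12+o(1)$, and the couplings not used are independent of the
path. The expected energy is thus $N/(8\sqrt\pi)+o(N)$. Since $8\sqrt\pi<15$,
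we get $F(\beta)\ge\beta/15-\ln(2d)$.

Next, $\EE Z_N(\beta)=\E\exp(\frac12\beta^2N|\rho|^2)$. For $d\ge2$ and small
$\beta$ this is $\e^{o(N)}$, by Lemma~\ref{lem:exp} with $\eta=1$ and by
Lemma~\ref{lem:planar}. Hence $\beta_c>0$.

Finally, let $d=1$ and suppose that $F(2\beta)=0$ for some $\beta>0$. Work with
the Gibbs measure on loops in the box of radius $k$, with $n$ large. On
$[0,2\beta]$ we have $-Cn/k^2\le z_n\le o(n)$. By convexity, both
$z_n'(\beta)$ and the mean relative entropy $\beta z_n'(\beta)-z_n(\beta)$ with
respect to $\P$ are $O(n/k^2)$. A pair of independent walks on $\Z$ is a
rotated planar simple walk. So Lemma~\ref{lem:planar} gives
$\E^{\otimes2}\e^{anQ}=\e^{o(n)}$, and the entropy inequality implies
$\EE\langle Q(S,S')\rangle=O(k^{-2})$. But Gaussian integration by parts gives
\[
 \frac{z_n'(\beta)}{\beta n}=\EE\langle Q(S,S)-Q(S,S')\rangle
 \ge\frac1{2k+1}-O(k^{-2}).
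\]
This is a contradiction for large $k$.\qed

\subsection{Brownian scaling and the first-order transition
(proofs of Theorems \ref{thm:coil} and \ref{thm:fo})}

As in \cite{HKW}, we truncate the maximal local time. We also use H\"older's
inequality in the form
\begin{equation}\label{eq:holder}
 Z_N(\beta;A)\le Z_N(\beta')^{\beta/\beta'}\,\P(A)^{1-\beta/\beta'}\qquad(\beta<\beta').
\end{equation}
For $d\ge3$ the number of visits to a site has a geometric tail. By a union
bound, $\P\{L_N^\star>\eta N\}$ is exponentially small for each $\eta>0$.

\begin{proof}[Proof of Theorem \ref{thm:coil}]
Take $\beta'\in(\beta,\beta_c)$ in \eqref{eq:holder}. Since $F(\beta')=0$,
$Z_N(\beta;L_N^\star>\eta N)$ is a.s.\ exponentially small for every $\eta>0$.
Since $F(\beta)=0$ and $Q\le L_N^\star/N$, part 1 follows.

The variable $\E H_N$ is centered Gaussian, and its variance tends to $v_2$.
The field $\tilde H:=H_N-\E H_N$ has covariance
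\[
 C(S,S')=\frac1N\sum_{i,j<N}(\one_{\{S_i=S_j\}}-p_{i-j})(\one_{\{S'_i=S'_j\}}-p_{i-j}).
\]
Apply Lemma~\ref{lem:lln} to $S$ and to the pair $(S,S')$, and also condition
the latter limit on $S$. This shows that $C(S,S)\to v_1-v_2$ and
$C(S,S')\to0$ in $\P^{\otimes2}$-probability. Moreover
$C(S,S)\le N|\rho|^2+v_2$.

Let $X_N:=\E[f(\mathscr S_N)\e^{\beta\tilde H}\one_{\{L_N^\star\le\eta N\}}]$, with
$\eta$ so small that Lemma~\ref{lem:exp} holds for $a=2\beta^2$. Integrating
out the couplings in $\EE X_N$ and $\EE X_N^2$ produces the weights
\[
 \e^{\beta^2C(S,S)/2}\quad\text{and}\quad
 \e^{\beta^2[C(S,S)+C(S',S')+2C(S,S')]/2}\le\e^{\beta^2[C(S,S)+C(S',S')]}.
\]
After truncation they are bounded in $L^2$, and they converge to constants in
probability. By Donsker's theorem,
$X_N\to\e^{\beta^2(v_1-v_2)/2}\,\E f(\mathscr B)$ in $L^2(\PP)$. The truncation is
negligible by the first paragraph. Taking $f=1$ proves part 3, and taking a
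ratio proves part 2.
\end{proof}

\begin{lemma}\label{lem:latent}
Suppose that $\beta_c>0$ and $\P(A_N)\le\e^{-\theta N+o(N)}$. Suppose also that
$Z_N(\beta;A_N^c)\le\e^{o(N)}$ in probability for all $\beta$ in a right
neighborhood of $\beta_c$. Then $F'(\beta_c+)\ge\theta/\beta_c$.
\end{lemma}

\begin{proof}
For such $\beta>\beta_c$, the positive free energy is carried by $A_N$. So
\eqref{eq:holder} gives
$0<(\beta/\beta')F(\beta')-(1-\beta/\beta')\theta$ for all $\beta'>\beta$. Let
$\beta\downarrow\beta_c$ to obtain $F(\beta')\ge\theta(\beta'-\beta_c)/\beta_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fo}]
Choose $\eta$ so that Lemma~\ref{lem:exp} holds for $a=2\beta_c^2$. Then
$\EE Z_N(\beta;L_N^\star\le\eta N)$ is bounded for $\beta\le2\beta_c$. This
proves the second assertion. Lemma~\ref{lem:latent} with
$A_N=\{L_N^\star>\eta N\}$ shows that the slope is positive, and convexity
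shows that it is finite.
\end{proof}

\subsection{Logarithmic diameter (proof of Theorem \ref{thm:fold})}

Let $F:=F(\beta)>0$, and take $\varepsilon$ and $\Lambda$ from
Proposition~\ref{prop:cc}. That proposition and (G1) give
\begin{equation}\label{eq:notfolded}
 \EE\,\P_N^\beta\{\text{not $\Lambda$-folded}\}\le C\e^{-cN}.
\end{equation}
Choose a finite $\varepsilon$-net $\mathcal N$ inside the set of subprobability
vectors $\lambda$ on $\Lambda$ with $\Phi_\Lambda(\lambda)\ge F/2$.

Let $I$ be an interval of $\ell<N$ monomers, and let $\lambda\in\mathcal N$.
Prescribe positions in $\Lambda$ for the one or two monomers next to $I$. Let
$\mathcal A$ be the event that some translate of the path takes these
positions, keeps all of $I$ outside $\Lambda$, and satisfies
$\rho(\Lambda)\ge1-\varepsilon$ and $|\rho|_\Lambda-\lambda|\le\varepsilon$. The
translate is unique.

\begin{lemma}\label{lem:cavity}
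$\EE\,\P_N^\beta(\mathcal A)\le C\e^{-c\ell}$, uniformly in $N$ and in the
choices above.
\end{lemma}

\begin{proof}
We compare the excursion with a loop inside the globule. The gain from the
loop is bounded below by the interpolation of Aizenman, Sims and Starr
\cite{ASS}, which needs no information on the law of the other monomers.

We may assume that $\ell$ is large and $\mathcal A$ is not empty. Let $\Omega$
be the set of restrictions $\omega$ to $I^c$ of the translated paths of
$\mathcal A$. Put
\[
 Y:=(2d)^{-(N-1-\ell)}\sum_{\omega\in\Omega}\exp\big(\beta H_N^{I^c}(\omega)\big),
\]
and let $\nu$ be the probability measure on $\Omega$ proportional to the
summands. Let $\EE_I$ integrate the couplings with an index in $I$. Neither
$Y$ nor $\nu$ depends on them.

On $\mathcal A$, a monomer of $I$ shares its site with at most $\varepsilon N$
monomers, so $H_N-H_N^{I^c}$ has variance at most $2\varepsilon\ell$. Each
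$\omega$ has at most $(2d)^\ell$ extensions. Hence
\begin{equation}\label{eq:exc}
 \EE_IZ_N(\beta;\mathcal A)\le Y\e^{\beta^2\varepsilon\ell}=Y\e^{F\ell/100}.
\end{equation}

Now fill $I$ instead with a loop $\sigma$ in $\Lambda$. Place it on a fixed
interval $J\subset I$ of even length $n\ge\ell-C$, and complete it by fixed
paths to the prescribed positions. Parity allows this because $\mathcal A$ is
not empty. Distinct pairs $(\omega,\sigma)$ are not translates of each other,
so
\begin{equation}\label{eq:fill}
 Z_N(\beta)\ge(2d)^{-C}Y\e^{\Xi},\qquad
 \Xi:=\ln\int\E_{n,\Lambda}\exp\big(\beta(H_N-H_N^{I^c})\big)\dd\nu .
\end{equation}
By (G2), $\EE_I\Xi$ can only decrease if $H_N-H_N^{I^c}$ is replaced by
\[
 U(\omega,\sigma):=\frac1{\sqrt N}\sum_{i\in J}\sum_{j\notin I}(g_{ij}+g_{ji})\one_{\{\sigma_i=\omega_j\}} .
\]
Normalize the overlap $R^\sigma$ and the profile $\rho^\sigma$ of loops by $n$.
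Normalize $R^\omega$ and $\rho^\omega$ by $N$, and restrict them to sites of
$\Lambda$. Then $|R^\omega|^2\le|\rho^\omega|^2\le|\lambda|^2+3\varepsilon$. The
covariance of $U$ is
\[
 2n\,R^\sigma\cdot R^\omega\le n|R^\sigma|^2+n(|\lambda|^2+3\varepsilon).
\]
The right side is the covariance of $H_n(\sigma)$ plus an independent Gaussian
variable that does not depend on $(\omega,\sigma)$. Also,
$\frac12\Var U=n\rho^\sigma\cdot\rho^\omega\ge n(\rho^\sigma\cdot\lambda-\varepsilon)$.
Subtract and add $\frac12\beta^2\Var U$ in the exponent, use this lower bound
for the added term, and apply (G3). In view of \eqref{eq:expand},
\[
 \EE_I\Xi\ge\varphi_n(\lambda)-\tfrac52\beta^2\varepsilon n
 =\varphi_n(\lambda)-Fn/40 .
\]
Since $\mathcal N$ is finite, this is at least $2F\ell/5$ for all large $\ell$.

The field in $\Xi$ has variance at most $2\beta^2\ell$. By (G1),
$\PP\{\Xi<F\ell/5\}\le\exp(-F^2\ell/(100\beta^2))$. On the complementary event,
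\eqref{eq:fill} gives
$\P_N^\beta(\mathcal A)\le C\e^{-F\ell/5}Z_N(\beta;\mathcal A)/Y$. Take
expectations and use \eqref{eq:exc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fold}]
Translate a $\Lambda$-folded path so that \eqref{eq:folded} holds. If
$\|S_i-S_j\|_1\ge2m+\Diam\Lambda$ with $m\ge1$, then $i$ or $j$ lies in a
maximal interval outside $\Lambda$ of some length $\ell\ge m$. For each $\ell$
this is covered by at most $C\ell$ events of the form $\mathcal A$. So
Lemma~\ref{lem:cavity} and \eqref{eq:notfolded} bound the left side of
\eqref{eq:tail} by $C\e^{-cu}+C\e^{-cN}$. Only $u\le N$ matters, and
\eqref{eq:tail} follows. A union bound over $i,j$ gives the upper bound in
\eqref{eq:diam}.

For the lower bound, work on $\mathcal G_N$. Cut the path into
$B:=\lfloor(N-1)/\ell\rfloor$ blocks of $\ell$ steps, where $\ell$ is of order
$\ln N$. Let $X$ be the matrix $(\one_{\{S_i=x\}})_{i,x}$. Then
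$H_N=\tr X^\top\Gamma X$ and $|\Gamma X|^2\le25N$. For at least $B/2$ blocks,
the rows of $\Gamma X$ in the interior of the block have total squared norm at
most $100\ell$. Modifying the interior of such a block changes $H_N$ by at most
$2\sqrt{100\ell}\sqrt{2\ell}+10\ell\le40\ell$.

If the diameter is at most $\ell/8$, any one of these blocks can be modified
so as to leave the ball of radius $\ell/8$ around the origin. The new path
determines the block, and it comes from at most $(2d)^\ell$ paths. Thus
\[
 \P_N^\beta\{\Diam\le\ell/8\}\le\frac2B\,(2d)^\ell\e^{40\beta\ell}.
\]
This tends to $0$ when $\ell$ is a small multiple of $\ln N$.
\end{proof}

\subsection{Overlap fluctuations (proof of Proposition \ref{prop:rsb})}

We show that at low temperature the heavily occupied sites of one replica
are almost determined by finitely many other replicas. So the thermal
fluctuations take place mostly in a bounded number of directions, and
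fluctuations of that kind are visible in the overlap.

Give $\R^N$ the inner product $(u,v):=N^{-1}\sum_iu_iv_i$, with norm
$\|\cdot\|$, and write $u\otimes u$ for the matrix $uu^\top/N$. Let
$S^0,S^1,\dots$ be replicas, with profiles $\rho^l$. Let $\sigma_x^l$ be the
indicator of $\{i:S_i^l=x\}$, and $T^l:=\sum_x\sigma_x^l\otimes\sigma_x^l$. The
nonzero eigenvalues of $T^l$ are the positive $\rho_x^l$. Moreover,
$Q(S^l,S^m)=\tr T^lT^m$ and $H_N(S^l)=N\tr\Gamma T^l$.

If a symmetric matrix $A$ is a function of $S^0,\dots,S^k$ alone, Gaussian
integration by parts gives
\begin{equation}\label{eq:ibp}
 \EE\langle\tr\Gamma A\rangle
 =\beta\,\EE\big\langle\tr A\big(T^0+\dots+T^k-(k+1)T^{k+1}\big)\big\rangle .
\end{equation}
In particular, with $\Delta^l:=T^l-\langle T^l\rangle$,
\begin{equation}\label{eq:energy}
 N^{-1}\EE\langle H_N\rangle=\beta\,\EE\langle|\Delta^0|^2\rangle .
\end{equation}

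\emph{Step 1: Residuals.} Choose an integer $K\ge3$ with
$6/\ln K\le(56/\beta)^{5/2}$, and put $\eta:=1/(K\ln K)$. Consider the partition
of the monomers generated by the sets $\{i:S_i^l=y\}$ with $1\le l\le k$ and
$\rho_y^l>\eta$. Let $\Pi_k$ be the orthogonal projection onto the vectors that
are constant on its atoms. These projections increase with $k$, and for
$k\le K$ their rank is at most $r:=(1+1/\eta)^K$. Define
\[
 Y_{k,x}:=(1-\Pi_k)\sigma_x^0,\quad\delta_{k,x}:=\|Y_{k,x}\|^2,\quad
 A_k:=\sum_x\rho_x^0\,Y_{k,x}\otimes Y_{k,x},
\]
\[
 a_k:=\EE\Big\langle\sum_x\rho_x^0\delta_{k,x}\Big\rangle,\qquad
 b_k:=\EE\Big\langle\sum_x\rho_x^0\delta_{k,x}^2\Big\rangle .
\]
The sequence $a_k\in[0,1]$ is nonincreasing, and $\sum_{k<K}1/(k+1)\ge\ln K$. As
in the energy-increment proofs of regularity lemmas, we can therefore fix
$k<K$ with
\begin{equation}\label{eq:incr}
 (k+1)(a_k-a_{k+1})\le1/\ln K .
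\end{equation}

\emph{Step 2: The left side of \eqref{eq:ibp}.} Write $Y=Y_{k,x}$ and
$\delta=\delta_{k,x}$. Since $Y$ is an indicator minus its conditional
expectation, $N^{-1}\sum_i|Y_i|=2\delta$. Split $Y=Y'+Y''$, where $Y'$ keeps the
entries larger than $t:=\delta^{2/5}$ in absolute value. Then $Y'$ has at most
$2\delta N/t$ nonzero entries, and $\|Y''\|^2\le2t\delta$. On $\mathcal G_N$,
\[
 (Y,\Gamma Y)\le5(2\delta/t)^{1/3}\delta+15\sqrt\delta\sqrt{2t\delta}\le28\,\delta^{6/5}.
\]
Off $\mathcal G_N$, use $\tr\Gamma A_k\le\|\Gamma\|_{\rm op}$. Jensen's inequality
and Lemma~\ref{lem:sparse} give
\begin{equation}\label{eq:lhs}
 \EE\langle\tr\Gamma A_k\rangle\le28\,b_k^{3/5}+O(N^{-1/2}).
\end{equation}

\emph{Step 3: The right side of \eqref{eq:ibp}.} We have
$(Y,T^0Y)\ge(Y,\sigma_x^0)^2=\delta^2$, and $(Y,T^lY)\ge0$ for all $l$. Separating
the eigenvalues of $T^{k+1}$ at $\eta$ shows that $T^{k+1}\le\Pi_{k+1}+\eta$.
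Therefore
\[
 (Y,T^{k+1}Y)\le\|\Pi_{k+1}Y\|^2+\eta=\delta_{k,x}-\delta_{k+1,x}+\eta .
\]
By \eqref{eq:incr}, the right side of \eqref{eq:ibp} for $A=A_k$ is at least
$\beta(b_k-2/\ln K)$. With \eqref{eq:lhs} this gives, for $N\ge N_\beta$,
\[
 b_k\le\frac{28}\beta\,b_k^{3/5}+\frac3{\ln K}.
\]
One of the two terms on the right is at least $b_k/2$. In either case
$b_k\le(56/\beta)^{5/2}$, and hence
\begin{equation}\label{eq:ak}
 a_k\le\sqrt{b_k}\le(56/\beta)^{5/4}.
\end{equation}

\emph{Step 4: Conclusion.} Fix the couplings and $S^1,\dots,S^k$. Then
$\Pi:=\Pi_k$ is fixed; let $\langle\cdot\rangle_0$ be the average over $S^0$. We
have
\[
 |\Delta^0|^2=|\Delta^0-\Pi\Delta^0\Pi|^2+|\Pi\Delta^0\Pi|^2 .
\]
A variance is at most a second moment, so
\[
 \langle|\Delta^0-\Pi\Delta^0\Pi|^2\rangle_0\le\langle|T^0-\Pi T^0\Pi|^2\rangle_0
 \le2\langle|(1-\Pi)T^0|^2\rangle_0=2\Big\langle\sum_x\rho_x^0\delta_{k,x}\Big\rangle_0 .
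\]
Let $\mathscr C$ be the covariance operator of $T^0$, acting on the Euclidean
space of matrices. Its squared Hilbert--Schmidt norm is
$\langle(\tr\Delta^0\Delta^1)^2\rangle$. The variable $\tr\Delta^0\Delta^1$ is
obtained by centering $Q(S^0,S^1)$ in each replica. This operation is an
orthogonal projection that kills constants, so
$\EE\|\mathscr C\|_{\rm HS}^2\le\mathscr V_N(\beta)$.

The map $A\mapsto\Pi A\Pi$ is a projection of rank at most $r^2$. By the
Cauchy--Schwarz inequality,
$\langle|\Pi\Delta^0\Pi|^2\rangle_0\le r\|\mathscr C\|_{\rm HS}$. Altogether,
\[
 \EE\langle|\Delta^0|^2\rangle\le2a_k+r\sqrt{\mathscr V_N(\beta)}.
\]
Since $2\cdot56^{5/4}<307$, the proposition follows from \eqref{eq:energy} and
\eqref{eq:ak}. No property of $\P$ was used.\qed

\subsection{The glass phase (proof of Theorem \ref{thm:rsb})}

By convexity, $\liminf_NN^{-1}\EE\langle H_N\rangle\ge F'(\beta-)$. So by
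Proposition~\ref{prop:rsb}, replica symmetry is broken whenever
\begin{equation}\label{eq:crit}
 F'(\beta-)>307\,\beta^{-1/4}.
\end{equation}
If $\beta\ge30\ln(2d)$, then $F'(\beta-)\ge F(\beta)/\beta\ge1/30$ by
Proposition~\ref{prop:bc}. This proves part 1.

For part 2 we show that the jump of the energy at $\beta_c$ stays bounded below
as $d\to\infty$. Let $d$ be large. Call a site heavy if $\rho_x>d^{-1/2}$, and
let $m$ be the fraction of the monomers that lie on heavy sites.

By \eqref{eq:green}, a walk started in a set of at most $\sqrt d$ sites returns
to that set with probability at most $d^{-1/3}$. The set of heavy sites takes
polynomially many values. Hence, with $C=C(d)$,
\begin{equation}\label{eq:heavy}
 \P\{Nm\ge j\}\le CN^Cd^{-j/3}\quad(j\ge0),
 \qquad\text{and so}\qquad\E\,d^{Nm/4}=\e^{o(N)}.
\end{equation}

Write $H_N=H'+H''$, where $H'$ collects the contacts at heavy sites. On
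$\mathcal G_N$ we have $H'\le5Nm^{4/3}$. For a fixed path, $H''$ is centered
Gaussian with variance $N\sum_{x\text{ not heavy}}\rho_x^2$. By
\eqref{eq:green}, $\kappa(d^{-1/2})=O(d^{-1/2})$. So Lemma~\ref{lem:exp} shows
that $\EE\E\,\e^{2\beta H''}$ is bounded in $N$ for $\beta\le60\ln d$. On
$\mathcal G_N$,
\[
 Z_N(\beta;m\le m_0)^2\le\E\exp\big(10\beta m_0^{1/3}Nm\big)\cdot\E\,\e^{2\beta H''}.
\]
By \eqref{eq:heavy}, this is at most $\e^{o(N)}$ in probability provided that
$\beta\le60\ln d$ and $40\beta m_0^{1/3}\le\ln d$.

Taking $m_0=1$ gives $\beta_c\ge(\ln d)/40$. Taking $m_0=2400^{-3}$ covers all
$\beta\le60\ln d$, whereas $\beta_c\le30\ln d$. Lemma~\ref{lem:latent} with
$A_N=\{m>m_0\}$ and $\theta=\frac13m_0\ln d$ now gives $F'(\beta_c+)\ge m_0/90$.
For every $\beta>\beta_c$ the left side of \eqref{eq:crit} is therefore at least
$m_0/90$, while the right side is at most $307(40/\ln d)^{1/4}$. So
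\eqref{eq:crit} holds for all $\beta>\beta_c$ once $d$ is large enough.\qed

\appendix
\section{The local times of the random walk}

We collect three estimates on $V_N:=\sum_x(L_N^x)^2=N^2|\rho|^2$. They are of a
classical kind; see \cite{BS} for finer results without truncation.

\begin{lemma}\label{lem:lln}
For a transient random walk with return probabilities $p_n$, we have
$V_N/N\to1+2\sum_{n\ge1}p_n$ in $L^1$.
\end{lemma}

\begin{proof}
The ergodic theorem applies to the contacts with $|i-j|\le k$. The others
contribute at most $2\sum_{n>k}p_n$ to $\E V_N/N$. Let $k\to\infty$.
\end{proof}

For $d\ge3$, let $G(x):=\sum_{n\ge0}\P\{S_n=x\}$ and
\[
 \kappa(\eta):=\sup\Big\{\sum_xG(x)f(x):\ 0\le f\le\eta,\ \sum_xf(x)\le1\Big\}.
\]
Since $G$ vanishes at infinity, $\kappa(\eta)\to0$ as $\eta\downarrow0$. We also
use the standard facts $\max_{x\ne0}G(x)=G(0)-1$ and $G(0)-1=O(1/d)$. They
imply that
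\begin{equation}\label{eq:green}
 \max_x\sum_{n\ge1}\P\{S_n=x\}=O(1/d),\qquad\kappa(\eta)=O(\eta+1/d),
\end{equation}
with absolute constants.

\begin{lemma}\label{lem:exp}
If $d\ge3$, $a>0$ and $8a\kappa(\eta)\le1$, then
\[
 \sup_N\E\exp\Big(\frac aN\sum_{x:\,L_N^x\le\eta N}(L_N^x)^2\Big)<\infty .
\]
\end{lemma}

\begin{proof}
The exponent is at most $\sum_{k<N}u_k$, where
$u_k:=(2a/N)(L_{k+1}^{S_k}\wedge\eta N)$. For large $N$, cut time into a bounded
number of blocks of length at most $N/(8aG(0))$. For $j\le k$,
\[
 L_{k+1}^{S_k}\wedge\eta N\le\big(L_{j+1}^{S_k}\wedge\eta N\big)+\#\{j<i\le k:S_i=S_k\}.
\]
Hence, given $S_0,\dots,S_j$, the sum of the $u_k$ from $j$ to the end of its
block has mean at most $2a\kappa(\eta)+\frac14\le\frac12$. We now use
Khas'minskii's argument. Expanding over ordered times shows that the $m$th
moment of the sum over a block, given the past, is at most $m!\,2^{-m}$. So each
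block contributes a factor of at most $2$.
\end{proof}

\begin{lemma}\label{lem:planar}
If $d=2$, there is $a>0$ such that $\E\exp(aV_N/N)=\e^{o(N)}$.
\end{lemma}

\begin{proof}
Project the walk onto a torus of side $m$, which can only increase $V_N$. Let
$P$ be the transition matrix and $\mathcal E(f):=f\cdot(1-P)f$. The profile takes
polynomially many values $\lambda$, and $|\rho|^2=2\lambda\cdot\rho-|\lambda|^2$
when $\rho=\lambda$. The growth rate of $\E\exp(2aN\lambda\cdot\rho)$ is at most
the logarithm of the top eigenvalue of $\e^{a\lambda}P\e^{a\lambda}$. By Jensen's
inequality, that eigenvalue is
\[
 \sup_{|f|=1}\frac{1-\mathcal E(f)}{\sum_x\e^{-2a\lambda_x}f_x^2}
 \le\sup_{|f|=1}\exp\big(2a\lambda\cdot f^2-\mathcal E(f)\big).
\]
Since $2\lambda\cdot f^2-|\lambda|^2\le\sum_xf_x^4$, we obtain
\[
 \limsup_N\frac1N\ln\E\,\e^{aV_N/N}\le\sup_{|f|=1}\Big(a\sum_xf_x^4-\mathcal E(f)\Big).
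\]
Ladyzhenskaya's inequality on the torus reads
$\sum_xf_x^4\le C(\mathcal E(f)+m^{-2})$ for $|f|=1$, with $C$ independent of $m$.
Take $a=1/C$ and let $m\to\infty$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}
\bibitem{ASS} M.~Aizenman, R.~Sims and S.~L.~Starr. Extended variational
principle for the Sherrington--Kirkpatrick spin-glass model.
\emph{Phys. Rev. B} 68 (2003), 214403.
\bibitem{AL} P.~M.~Aronow and P.~Lopatto. Overlap structure of mixed even
$p$-spin models. arXiv:2609.17442.
\bibitem{BHP} Q.~Berger, F.~den Hollander and J.~Poisat. Annealed scaling for a
charged polymer in dimensions two and higher. arXiv:1708.06707.
\bibitem{BoS} E.~Bolthausen and U.~Schmock. On self-attracting $d$-dimensional
random walks. \emph{Ann. Probab.} 25 (1997).
\bibitem{BCHIM} J.~Boursier, H.-B.~Chen, F.-H.~Ho, V.~Issa and J.-C.~Mourrat.
Free energy of non-convex vector spin glasses. arXiv:2610.18744.
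\bibitem{BS} D.~C.~Brydges and G.~Slade. The diffusive phase of a model of
self-interacting walks. \emph{Probab. Theory Related Fields} 103 (1995).
\bibitem{BW} J.~D.~Bryngelson and P.~G.~Wolynes. Spin glasses and the
statistical mechanics of protein folding.
\emph{Proc. Natl. Acad. Sci. USA} 84 (1987), 7524--7528.
\bibitem{CHPP} F.~Caravenna, F.~den Hollander, N.~P\'etr\'elis and J.~Poisat.
Annealed scaling for a charged polymer. arXiv:1509.02204.
\bibitem{Chen} H.-B.~Chen. Self-overlap correction simplifies the Parisi formula
for vector spins. \emph{Electron. J. Probab.} 28 (2023); arXiv:2303.16284.
\bibitem{CM} H.-B.~Chen and J.-C.~Mourrat. On the free energy of vector spin
glasses with non-convex interactions. arXiv:2311.08980.
\bibitem{GO88a} T.~Garel and H.~Orland. Mean-field model for protein folding.
\emph{Europhys. Lett.} 6 (1988).
\bibitem{GO88b} T.~Garel and H.~Orland. Chemical sequence and spatial structure
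in simple models of biopolymers. \emph{Europhys. Lett.} 6 (1988).
\bibitem{GOP} T.~Garel, H.~Orland and E.~Pitard. Protein folding and
heteropolymers. arXiv:cond-mat/9706125.
\bibitem{Gu} F.~Guerra. Broken replica symmetry bounds in the mean field spin
glass model. \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{GT} F.~Guerra and F.~L.~Toninelli. The thermodynamic limit in mean
field spin glass models. \emph{Comm. Math. Phys.} 230 (2002).
\bibitem{HKW} Y.~Hu, D.~Khoshnevisan and M.~Wouts. Charged polymers in the
attractive regime: a first-order transition from Brownian scaling to
four-point localization. arXiv:1011.1452.
\bibitem{Ka} J.-P.~Kahane. Sur le chaos multiplicatif.
\emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{MMM} A.~Montanari, M.~M\"uller and M.~M\'ezard. Phase diagram of random
heteropolymers. \emph{Phys. Rev. Lett.} 92 (2004), 185509.
\bibitem{MV} C.~Mukherjee and S.~R.~S.~Varadhan. Brownian occupation measures,
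compactness and large deviations. \emph{Ann. Probab.} 44 (2016).
\bibitem{PaBook} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}.
Springer, 2013.
\bibitem{PaPotts} D.~Panchenko. Free energy in the Potts spin glass.
\emph{Ann. Probab.} 46 (2018).
\bibitem{PS} L.~A.~Pastur and M.~V.~Shcherbina. Absence of self-averaging of the
order parameter in the Sherrington--Kirkpatrick model.
\emph{J. Stat. Phys.} 62 (1991).
\bibitem{Po} J.~Poisat. Variational representation and estimates for the free
energy of a quenched charged polymer model. arXiv:2502.18964.
\bibitem{SG} E.~I.~Shakhnovich and A.~M.~Gutin. Formation of unique structure in
polypeptide chains. \emph{Biophys. Chem.} 34 (1989).
\bibitem{Ta} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006).
\bibitem{To} F.~L.~Toninelli. About the Almeida--Thouless transition line in the
Sherrington--Kirkpatrick mean-field spin glass model.
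\emph{Europhys. Lett.} 60 (2002).
\end{thebibliography}
\end{small}

\end{document}
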